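\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\inv}{\operatorname{inv}}

\begin{document}

\title[Comparable permutations in the strong Bruhat order]{An asymptotic formula and a scaling limit for comparable permutations in the strong Bruhat order}
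\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How likely are two random permutations of $n$ letters to be comparable in the strong Bruhat order? Hammett and Pittel raised this question in 2006. Christo and Michelen recently showed that the probability is $\exp(-\Theta(\log^2 n))$, and conjectured that the constant in the exponent is the persistence exponent $\psi$ of the Brownian sheet. We prove an asymptotic formula: the probability is $(A+o(1))n^{-\alpha}\exp(-\psi\log^2n)$ for constants $A>0$ and $\alpha$. We also find the scaling limit of a uniformly random comparable pair. It is a Brownian pillow conditioned to be positive, a two-parameter analogue of the Brownian excursion. In particular, the length of a random Bruhat interval, divided by $n^{3/2}$, has a limit law.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{(strong) Bruhat order} on $S_n$ is generated by the transpositions that increase the number of inversions. It can be tested by counting. For $\pi,\tau\in S_n$ put
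\[
X(a,b)=\#\{i\le a:\pi(i)\le b\},\qquad Y(a,b)=\#\{i\le a:\tau(i)\le b\},\qquad Z=X-Y.
\]
Then $\pi\le\tau$ if and only if $Z(a,b)\ge0$ for all $a,b$ \cite[Thm.~2.1.5]{BB}. The order describes containment of Schubert varieties. Its intervals $[\pi,\tau]$ index Richardson varieties, whose dimension is the length $\inv(\tau)-\inv(\pi)$ of the interval.

We study how many intervals there are and what a typical one looks like. Let $\pi$ and $\tau$ be independent and uniform. Hammett and Pittel \cite{HP} proved that $c(0.708)^n\le\P(\pi\le\tau)\le Cn^{-2}$, and Boretsky, Cornejo, Hodges, Horn, Lesnevich and McAllister \cite{BCH} raised the lower bound to $\exp(-n^{1/2+o(1)})$. Christo and Michelen \cite{CM} then showed that $\P(\pi\le\tau)=\exp(-\Theta(\log^2n))$ by treating comparability as a persistence event for $Z$. The analogous event for the Brownian sheet $B$ was studied in \cite{CKS,LS}, and Molchan \cite{Mol} proved that there is $\psi\in(0,\infty)$ with
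\[
\P\Big(\min_{s,t\le T}B(s,t)\ge-1\Big)=\exp\big(-(\psi+o(1))\log^2T\big).
\]
It is conjectured in \cite{CM} that $\log\P(\pi\le\tau)\sim-\psi\log^2n$. Our first theorem implies this conjecture and determines the probability itself up to a factor $1+o(1)$.

\begin{theorem}\label{th:main}
There are constants $A,c>0$ and $\alpha\in\R$ so that for independent uniform $\pi,\tau\in S_n$,
\[
\P(\pi\le\tau)=\Big(1+O\big(e^{-(\log n)^c}\big)\Big)\,A\,n^{-\alpha}\exp(-\psi\log^2n).
\]
\end{theorem}

The number of intervals in $S_n$ is $(n!)^2$ times this probability. The constants $A$ and $\alpha$ arise as limits. As with $\psi$, we have no closed form for them.

The \emph{Brownian pillow} $\bb$ is the centered Gaussian field on $[0,1]^2$ with covariance $(s\wedge s'-ss')(t\wedge t'-tt')$. Let $V_n\in C([0,1]^2)$ be the bilinear interpolation of $V_n(a/n,b/n)=Z(a,b)/\sqrt{2n}$. Without conditioning, $V_n$ converges to $\bb$ (compare \cite{BJ}). Our second theorem gives the limit for a comparable pair.

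\begin{theorem}\label{th:limit}
As $\delta\downarrow0$, the law of $\bb$ conditioned to be nonnegative on $[\delta,1-\delta]^2$ converges weakly in $C([0,1]^2)$. The limit field $\ee$ is almost surely positive on $(0,1)^2$. If $[\pi,\tau]$ is a uniformly random Bruhat interval of $S_n$, then in distribution
\[
V_n\longrightarrow\ee\qquad\text{and}\qquad \frac{\inv(\tau)-\inv(\pi)}{n^{3/2}}\longrightarrow2\sqrt2\int_0^1\!\!\int_0^1\ee(s,t)\,ds\,dt.
\]
\end{theorem}

Both theorems follow from one decoupling estimate, Proposition~\ref{pr:decouple}: under the conditioning, constraints at distant scales have almost no effect on each other.

\subsection{Proof outline}

In logistic coordinates $(u,v)$, the normalized field $Z$ resembles a stationary Gaussian field on the diamond $|u|+|v|\le\log n$. Near the sides of the diamond, $Z$ counts a bounded number of points and is not close to Gaussian. Given decoupling, $\log\P(\pi\le\tau)$ is an integral of local terms. The area of the diamond contributes $-\psi\log^2n$, its sides contribute $-\alpha\log n$, and its corners contribute $\log A$.

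A Gaussian field conditioned to be positive is log-concave, and we prove decay of its correlations with the Helffer--Sj\"ostrand formula \cite{HS}. Permutations have no such convexity, so information might travel along the sides of the diamond. We rule this out by showing that, on crossing a band of rows, the conditioned pair forgets its past with probability bounded below. The idea that a one-dimensional boundary layer cannot sustain correlations goes back to Martinelli, Olivieri and Schonmann \cite{MOS} for spin systems.

There are two main difficulties. First, we need a Gaussian approximation with bounded \emph{relative} error on regions that reach within constant distance of the sides (Proposition~\ref{pr:compare}). Second, one point of $\pi$ far outside the diamond raises $Z$ along a long stretch of a side, so the conditioning favors such points. We show that they remain rare by splitting such a point into a staircase of points (Lemma~\ref{lem:isolated}). As in \cite{CM}, we rely throughout on the correlation inequality of Johnson, Leader and Long \cite{JLL}.

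Sections~\ref{sec:gauss} and~\ref{sec:cond} contain these estimates, and Section~\ref{sec:decouple} proves decoupling. We deduce the two theorems in Sections~\ref{sec:formula} and~\ref{sec:limit}.

\section{Preliminaries}

Throughout, $n$ is large, $L=\log n$, $[x]=\{1,\dots,\lfloor x\rfloor\}$ and $\bar b=\min\{b,n-b\}$. The constants $C,c>0$ may change from line to line, and $\asymp$ means equality up to constant factors. On $\R^2$ we use the $\ell^1$ norm.

We identify $\pi$ with its \emph{points} $(i,\pi(i))$, where $i$ is the row and $\pi(i)$ the column. For $Q\subset[n]^2$, let $X(Q)$ and $Y(Q)$ count the points of $\pi$ and $\tau$ in $Q$, and let $Z(Q)=X(Q)-Y(Q)$. A \emph{site} is a pair $(a,b)\in[n-1]^2$. Its \emph{position} is $(u,v)=(\lambda(a/n),\lambda(b/n))$, where $\lambda(s)=\log\frac s{1-s}$. Put
\[
\sigma(a,b)^2=\frac{2a(n-a)b(n-b)}{n^3}\asymp\frac{\bar a\bar b}n\asymp e^{L-|u|-|v|}.
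\]
A \emph{cell} is a square $z+[0,1)^2$ with $z\in\Z^2$. We identify a subset of $\R^2$ with the set of sites positioned in it. For a set $S$ of sites, let $E_S=\{Z\ge0\text{ on }S\}$ and $\mu_S=\P(\cdot\,|\,E_S)$. We will use four basic facts.

\emph{Symmetry.} We may transpose both permutations. We may also reverse the rows, or the columns, and interchange $\pi$ with $\tau$. These maps preserve $\P$ and turn $Z(a,b)$ into $Z(b,a)$, $Z(n-a,b)$ and $Z(a,n-b)$. The \emph{mirror image} of a set is its image under reversal of the columns.

\emph{Correlation.} An event is \emph{increasing} if it is preserved when the function $X(\cdot,\cdot)$ increases and $Y(\cdot,\cdot)$ decreases. Any two increasing events satisfy $\P(\cA\cap\cB)\ge\P(\cA)\P(\cB)$. This is \cite[Thm.~1]{JLL} applied to each permutation in turn, as in \cite{CM}. We call it FKG. Increasing events of a Gaussian vector with nonnegative covariances satisfy the same inequality \cite{Pitt}.

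\emph{Resampling.} Given the points outside a rectangle $R$, the points of $\pi$ in $R$ form a uniform bijection between the unused rows and columns. The same holds independently for $\tau$. In particular FKG holds conditionally.

\emph{Histories.} A \emph{history} of length $a$ consists of the first $a$ rows of both permutations. Its \emph{profile} is the pair $(X(a,\cdot),Y(a,\cdot))$. For $a'\ge a$ we have
\begin{equation}\label{eq:code}
X(a',b)=X(a,b)+X^\circ\big(a'-a,\;b-X(a,b)\big),
\end{equation}
where $X^\circ$ is the counting function of a uniform element of $S_{n-a}$ independent of the history. The right side is nondecreasing and $1$-Lipschitz in $X(a,b)$.

Call a rectangle $Q$ \emph{$M$-balanced} if $X(Q)$ and $Y(Q)$ are within $M(1+\sqrt{|Q|/n})$ of $|Q|/n$. Call it \emph{$M$-tame} if all of its subrectangles are $M$-balanced.

\begin{lemma}\label{lem:fill}
Let $R=R_1\times R_2$ be a rectangle with $|R|/n\ge M^4$ and $M\ge4$. Condition on the points outside $R$, and suppose all subrectangles $I\times R_2$ and $R_1\times J$ are $M$-balanced. Let $B=B_1\times B_2\subset R$ and $\vartheta=\max_r|B_r|/|R_r|$. For each rectangle $Q\subset B$, the conditional means of $X(Q)$ and $Y(Q)$ are within $C(1+M\sqrt\vartheta)(1+\sqrt{|Q|/n})$ of $|Q|/n$. If $M'\ge C(1+M\sqrt\vartheta)$ with $C$ large, then $B$ is $M'$-tame except with conditional probability $C(1+|B|/n)^4e^{-cM'}$.
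\end{lemma}

\begin{proof}
Let $m=|R|/n$, and let $Q$ occupy fractions $\theta_1,\theta_2\le\vartheta$ of the rows and columns of $R$. Then $X(Q)$ is hypergeometric with mean $(m\theta_1+e_1)(m\theta_2+e_2)/(m+e)$, where $|e_r|\le M(1+\sqrt{m\theta_r})$ and $|e|\le M(1+\sqrt m)\le m/2$. This differs from $m\theta_1\theta_2=|Q|/n$ by
\[
O\big(|e_1|\theta_2+|e_2|\theta_1+|e|\theta_1\theta_2+|e_1e_2|/m\big),
\]
which gives the first claim. Bernstein's inequality holds for sampling without replacement \cite{Hoe}. So for any fixed $c'>0$, a deviation of $c'M'(1+\sqrt{|Q|/n})$ from the conditional mean has probability at most $2e^{-cM'}$. Take a grid with $O(1+|B|/n)$ lines in each direction, so that every $Q\subset B$ lies between two grid rectangles whose areas differ by $O(n)$. A union bound over the grid rectangles finishes the proof.
\end{proof}

In particular, $[n]^2$ is $L^5$-tame except with probability $e^{-2L^4}$.

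\section{Gaussian comparison}\label{sec:gauss}

Let $U$ be the centered Gaussian field on $\R^2$ with covariance $\Gamma(z-z')=e^{-|z-z'|/2}$. We may take
\[
\bb(s,t)=\sqrt{s(1-s)t(1-t)}\;U(\lambda(s),\lambda(t)).
\]
For a finite set $\cQ\subset\R^2$ and $f:\cQ\to\R$, put $\Phi(f)=\log\P(U\ge f\text{ on }\cQ)$. Below, $x$ and $x'$ denote cells, $|x-x'|$ is the distance between their centers, and no constant depends on $\cQ$.

\begin{lemma}\label{lem:shift}
If $f,f'\le M_x$ on each cell $x$, where $M_x\ge1$, then $|\Phi(f)-\Phi(f')|\le C\sum_xM_x^2\max_{\cQ\cap x}|f-f'|$.
\end{lemma}

\begin{lemma}\label{lem:interact}
If $g_1,g_2$ are smooth and compactly supported, then
\[
|\Phi(g_1+g_2)-\Phi(g_1)-\Phi(g_2)+\Phi(0)|\le C\sum_{x,x'}\|g_1\|_{C^4(x)}\|g_2\|_{C^4(x')}e^{-|x-x'|/8}.
\]
\end{lemma}

We next compare permutations with $U$. Let $\widetilde X_1,\widetilde X_2$ be the centered counting functions of independent uniform elements of $S_{k_1}$ and $S_{k_2}$, and let $m>0$. For $q=(\lambda(s),\lambda(t))\in\cQ$ choose indices $a_{r,q},b_{r,q}\in[k_r]$ for $r=1,2$, and set
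\[
\sigma_q^2=2ms(1-s)t(1-t),\qquad \xi_q=\frac{\widetilde X_1(a_{1,q},b_{1,q})-\widetilde X_2(a_{2,q},b_{2,q})}{\sigma_q}.
\]

\begin{proposition}\label{pr:compare}
Assign numbers $\Lambda_x$ to the cells meeting $\cQ$ so that $\Lambda_{x'}\le2\Lambda_xe^{|x-x'|}$ and $\delta:=\sum_x\Lambda_x^{-1/100}$ is at most a small absolute constant. Suppose that for every $q\in\cQ\cap x$:
\begin{enumerate}
\item the ratios $\frac{a_{r,q}}{ms},\ \frac{k_r-a_{r,q}}{m(1-s)},\ \frac{b_{r,q}}{mt},\ \frac{k_r-b_{r,q}}{m(1-t)}$ are within $1/\Lambda_x$ of $1$;
\item $\sigma_q\ge\Lambda_x$, $\log|\cQ\cap x|\le\Lambda_x^{1/100}$ and $f(q)\le\Lambda_x^{1/100}$.
\end{enumerate}
Then $\log\P(\xi\ge f)=\Phi(f)+O(\delta)$.
\end{proposition}

Before proving these statements we record two consequences.

\begin{corollary}\label{cor:cell}
Every cell satisfies $\P(E_x)\ge c$. For $a,b\le n/2$ we have $\P(E_{[a]\times[b]})\ge\exp(-C\log^2(2+ab/n))$. Every $S$ satisfies $\P(E_S)\ge e^{-CL^2}$.
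\end{corollary}

\begin{proof}
By symmetry we work in the quadrant $a,b\le n/2$. If $ab=O(n)$ then $\P(Y(a,b)=0)\ge c$, which handles the cells where $\sigma$ is bounded. Suppose instead that the minimum $\Lambda$ of $\sigma$ on $x$ exceeds a large constant. Divide the sites of $x$ into $O(\Lambda^6)$ rectangular blocks of diameter at most $\Lambda^{-3}$ in position. Then $E_x$ holds if $X(q^-)\ge Y(q^+)$ for the lowest and highest corners $q^\pm$ of every block. Proposition~\ref{pr:compare} applies to this event with $m=n$ and $f=O(1)$, and gives $\P(E_x)\ge c$.

The box $[a]\times[b]$ is covered by $O(\log^2(2+ab/n))$ cells and $O(\log(2+ab/n))$ boxes $[a']\times[b']$ of area $O(n)$. The remaining claims follow from FKG.
\end{proof}

\begin{corollary}\label{cor:bulk}
Let $B\subset\R^2$ be a box with sides in $[1,2L^{1/9}]$ on which $L-|u|-|v|\ge3L^{1/4}$. Let $z_1,\dots,z_k\in B$ with $k\ge0$ fixed, let $\hat z_i$ be a site of $B$ nearest to $z_i$, and let $|r_i|\le L^{100}$. Then
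\[
\P\big(E_B,\ Z(\hat z_i)\ge r_i\sigma(\hat z_i)\ \forall i\big)=\P\big(U\ge0\text{ on }B,\ U(z_i)\ge r_i\ \forall i\big)+O(e^{-cL^{1/4}}).
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{pr:compare} to all sites of $B$, with $\Lambda_x=\Lambda=\exp(L^{1/4})$. These sites are $\Lambda^{-1}$-dense in $B$. Except with probability $O(\Lambda^{-1})$, the oscillation of $U$ over that distance is at most $\Lambda^{-1/3}$ throughout $B$. Lemma~\ref{lem:shift} absorbs this change in the thresholds.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:shift} and \ref{lem:interact}}

\begin{proof}[Proof of Lemma \ref{lem:shift}]
The function $\Phi$ is nonincreasing, and it is concave by Pr\'ekopa's theorem \cite{Pre}. We pass through $\max\{f,f'\}$ and change one cell at a time. For $\eta>0$, concavity and Gaussian FKG give
\[
\Phi(f-\eta\one_x)-\Phi(f)\le\eta\big(\Phi(f)-\Phi(f+\one_x)\big)\le-\eta\log\P(U\ge M_x+1\text{ on }x).
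\]
Conditioning on $U$ at one point of $x$ shows that the last probability is at least $e^{-CM_x^2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:interact}]
Let $\Cov_f$ denote covariance given that $U\ge f$ on $\cQ$. We first show that
\begin{equation}\label{eq:cov}
|\Cov_f(U(z),U(z'))|\le Ce^{-|z-z'|/8}
\end{equation}
for all $f,z,z'$. Let $\Sigma$ be the covariance matrix of $U$ on $\cQ\cup\{z,z'\}$. By approximation, we may replace each constraint by a weight $e^{-V_q(U(q))}$ with $V_q$ smooth and convex and $V_q''$ bounded. The Helffer--Sj\"ostrand formula \cite{HS} then says that the covariance equals $\E\chi_z$, where the vector field $\chi$ solves
\[
(\mathcal L+D+\Sigma^{-1})\chi=e_{z'}.
\]
Here $\E$ refers to the weighted measure, $\mathcal L\ge0$ is the negative of its Langevin generator acting on each coordinate, and $D=\operatorname{diag}(V_q'')\ge0$.

We use exponential weights as in \cite{CT}. Let $u_q$ be the first coordinate of $q$ and let $\gamma=\pm1/4$. Set $T=\operatorname{diag}(e^{\gamma(u_q-u_{z'})})$ and $\Sigma_\gamma=T\Sigma T^{-1}$. The Fourier transform of $e^{\gamma u-|u|/2}$ is $(\frac12-\gamma+i\zeta)^{-1}+(\frac12+\gamma-i\zeta)^{-1}$. Both its real part and its modulus are comparable to $(\frac14+\zeta^2)^{-1}$, the transform of $e^{-|u|/2}$. Hence every real vector $k$ satisfies
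\[
\langle\Sigma_\gamma k,k\rangle\ge c\langle\Sigma k,k\rangle,\qquad \max_q|(\Sigma_\gamma k)_q|^2\le C\langle\Sigma k,k\rangle.
\]
Write $T\chi=\Sigma_\gamma k$, so that $(\mathcal L+D)T\chi+k=e_{z'}$. Pairing with $T\chi$ gives $\E\langle\Sigma_\gamma k,k\rangle\le\E(\Sigma_\gamma k)_{z'}$. Thus $\E\langle\Sigma k,k\rangle\le C$ and $|\E\chi_z|\le Ce^{-\gamma(u_z-u_{z'})}$. Choosing the sign of $\gamma$ and the better of the two coordinates proves \eqref{eq:cov}.

Now let $\mathcal D=(\frac14-\partial_u^2)(\frac14-\partial_v^2)$, so that $g=\Gamma*\mathcal Dg$ for smooth compactly supported $g$. The Cameron--Martin formula gives, at $f=s_1g_1+s_2g_2$,
\[
\partial_{s_1}\partial_{s_2}\Phi(f)=\iint\mathcal Dg_1(z)\,\mathcal Dg_2(z')\big[\Cov_f(U(z),U(z'))-\Gamma(z-z')\big]\,dz\,dz'.
\]
Apply \eqref{eq:cov} and integrate over $(s_1,s_2)\in[0,1]^2$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:compare}}

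We smooth the constraints and interpolate between $\xi$ and $U$ by Stein's method, in the spirit of \cite{CCK,Rol}, using the coupling of Bolthausen \cite{Bol}. The smoothing is chosen so that every error term is a multiple of the quantity being estimated.

Let $\beta_x=\Lambda_x^{1/10}$, $\eta_x=\Lambda_x^{-1/20}$ and $\kappa_x=e^{-\beta_x\eta_x}$. For $g,z\in\R^\cQ$ define
\[
W_g(z)=\prod_x\Big(1+\sum_{q\in\cQ\cap x}e^{-\beta_x(z_q-g_q)}\Big)^{-1},\qquad\|z\|=\sum_x\beta_x\max_{q\in\cQ\cap x}|z_q|.
\]
For $r\le3$, the partial derivatives of $W=W_g$ in variables from cells $x_1,\dots,x_r$ have absolute values summing to at most $C\beta_{x_1}\cdots\beta_{x_r}W$. In particular $|D^rW[d_1,\dots,d_r]|\le CW\prod_i\|d_i\|$. Also $\log W$ is $1$-Lipschitz for $\|\cdot\|$. We claim that
\begin{equation}\label{eq:soft}
\log\E W(\xi)=\log\E W(U)+O(\delta).
\end{equation}

Write $\xi=\xi^1+\xi^2$ for the contributions of the two permutations. Denote the first permutation by $\pi$ and put $k=k_1$. Then $\xi^1=\sum_iH(i,\pi(i))$, where
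\[
H(i,j)_q=\sigma_q^{-1}\big(\one_{i\le a_{1,q}}-a_{1,q}/k\big)\big(\one_{j\le b_{1,q}}-b_{1,q}/k\big).
\]
The array $H$ has zero row and column sums, and $\|H(i,j)\|\le1$. By (1), the contribution of a cell satisfies $k^{-1}\sum_{i,j}\max_{q\in x}|H(i,j)_q|^3\le C/\Lambda_x$. Minkowski's inequality therefore gives
\begin{equation}\label{eq:third}
\frac1k\sum_{i,j}\|H(i,j)\|^3\le C\Big(\sum_x\beta_x\Lambda_x^{-1/3}\Big)^3\le C\delta.
\end{equation}

Fix $\theta\in[0,\pi/2]$. Evaluate $W$ and its derivatives at $\xi\sin\theta+U\cos\theta$, with $U$ independent of $\xi$, and regard them as functions of the first permutation. Let $\pi'$ be obtained from $\pi$ by exchanging the values in two uniformly chosen distinct rows $I,I'$, and let $\Delta$ be the resulting change in $\xi^1$. Then $\E[\Delta\,|\,\pi]=-2\xi^1/(k-1)$. By exchangeability,
\[
\E\,DW[\xi^1]=\frac{k-1}4\,\E\big(DW(\pi')-DW(\pi)\big)[\Delta],\qquad\Cov(\xi^1)=\frac{k-1}4\,\E\,\Delta\otimes\Delta.
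\]
The vector $\Delta$ depends only on $I,I'$ and $J=\pi(I)$, $J'=\pi(I')$. We may generate $\pi$ from a uniform permutation $\pi^\circ$ independent of these four indices, using at most two transpositions to force $\pi(I)=J$ and $\pi(I')=J'$. Let $\Theta$ be the sum of $\|H(i,j)\|$ over
\[
i\in\{I,I',(\pi^\circ)^{-1}J,(\pi^\circ)^{-1}J'\},\qquad j\in\{J,J',\pi^\circ I,\pi^\circ I'\}.
\]
Taylor's theorem gives
\[
\big(DW(\pi')-DW(\pi)\big)[\Delta]=\sin\theta\,D^2W(\pi^\circ)[\Delta,\Delta]+O\big(\Theta^3W(\pi^\circ)\big).
\]
Given $\pi^\circ$, each of the sixteen entries in $\Theta$ either has bounded density with respect to the uniform law on $[k]^2$, or is a uniformly chosen point of $\pi^\circ$. One transposition changes $W$ by a bounded factor, so $\E[W\,|\,\pi^\circ(i)=j]\le C\,\E W$. In both cases \eqref{eq:third} applies and gives $k\,\E[\Theta^3W(\pi^\circ)]\le C\delta\,\E W$. Therefore
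\[
\E\,DW[\xi^1]=\sin\theta\,\langle\E D^2W,\Cov(\xi^1)\rangle+O(\delta\,\E W),
\]
and the same holds for $\xi^2$. Gaussian integration by parts gives $\E\,DW[U]=\cos\theta\,\langle\E D^2W,\Cov(U)\rangle$.

For a uniform element of $S_k$, the covariance of the counts at $(a,b)$ and $(a',b')$ is
\[
\frac{(a\wedge a')(k-a\vee a')(b\wedge b')(k-b\vee b')}{k^2(k-1)}.
\]
So by (1), $\Cov(\xi_q,\xi_{q'})=\Gamma(q-q')(1+O(\Lambda_x^{-1}+\Lambda_{x'}^{-1}))$ for $q\in x$ and $q'\in x'$. It follows that
\[
\Big|\frac d{d\theta}\log\E W\Big|\le C\delta+C\sum_{x,x'}\beta_x\beta_{x'}\Lambda_x^{-1}e^{-|x-x'|/2}\le C\delta,
\]
which proves \eqref{eq:soft}.

It remains to remove the smoothing. Write $\eta$ for the function equal to $\eta_x$ on $x$, and let $g=f\pm\eta$. Pointwise,
\begin{equation}\label{eq:sandwich}
e^{-C\delta}\one_{\{z\ge g+\eta\}}\le W_g(z)\le\prod_x\big(\one_{\{z\ge g-\eta\text{ on }x\}}+\kappa_x\big).
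\end{equation}
Let $\zeta$ be $\xi$ or $U$, and let $p_x=\P(\zeta\ge g-\eta\text{ on }x)$. Expanding the product and applying FKG to each term gives
\[
\E W_g(\zeta)\le\P(\zeta\ge g-\eta)\prod_x(1+\kappa_x/p_x).
\]
For $U$ we have $p_x\ge\exp(-C\Lambda_x^{1/50})$. The same bound holds for $\xi$, by \eqref{eq:soft} and \eqref{eq:sandwich} applied to the single cell $x$, because $\kappa_x=\exp(-\Lambda_x^{1/20})$ is much smaller. So the last product is $e^{O(\delta)}$. Using both signs in $g$, we obtain
\[
\Phi(f+2\eta)-C\delta\le\log\P(\xi\ge f)\le\Phi(f-2\eta)+C\delta.
\]
Lemma~\ref{lem:shift} completes the proof, since $\sum_x\Lambda_x^{1/50}\eta_x\le\delta$. \qed

\section{Estimates under the conditioning}\label{sec:cond}

Set $K=L^{1/100}$, and let $\eps>0$ be a small absolute constant, to be chosen in Section~\ref{sec:decouple}. Fix a set $S$ of sites. For a history $p$ of length $a_0$, let $S^+$ be the part of $S$ in rows after $a_0$, and define
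\[
h(p)=\P(E_{S^+}\,|\,p),\qquad\mu^p=\P(\cdot\,|\,p,E_{S^+}).
\]
Call $p$ \emph{admissible} if $a_0\le n/2$ and:
\begin{itemize}
\item $[a_0]\times[n]$ is $L^5$-tame;
\item $p$ has no point in $[a_0]\times[e^{-K/2}n/a_0]$ or its mirror image;
\item $h(p)\ge e^{-L^3}$.
\end{itemize}
The empty history is admissible, and for it $\mu^p=\mu_S$. For admissible $p$, Lemma~\ref{lem:fill} applied to $(a_0,n]\times[n]$ shows that
\begin{equation}\label{eq:crude}
\P\big([n]^2\text{ is not }CL^5\text{-tame}\,\big|\,p\big)\le e^{-2L^4},\qquad \mu^p\big([n]^2\text{ is not }CL^5\text{-tame}\big)\le e^{-L^4}.
\end{equation}
Near the sides of the diamond we need bounds that do not grow with $L$. In the next two lemmas, $p$ is admissible of length $a_0$ and $a\ge e^Ka_0$. By symmetry both lemmas also hold for the mirror images.

\begin{lemma}\label{lem:tame}
Let $e^{90K}\le a\le ne^{-90K}$ and $B_y=[ae^y]\times[e^yn/a]$. For $1\le y\le K$,
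\[
\mu^p(B_y\text{ is not }e^{\eps y}\text{-tame})\le C\exp(-e^{\eps y/2})+e^{-L^4}.
\]
\end{lemma}

\begin{lemma}\label{lem:isolated}
Let $e^{100K}\le a\le ne^{-100K}$ and $1\le\ell\le K$. The $\mu^p$-probability that $\pi$ or $\tau$ has a point in $[a]\times[e^{-\ell}n/a]$ is at most $C\exp(-\ell^{1/10})$.
\end{lemma}

The last lemma of this section lets us raise $Z$ by a small fraction of its standard deviation at little cost. Write $\sigma_x$ for the value of $\sigma$ at some site of the cell $x$.

\begin{lemma}\label{lem:lift}
Let $p$ be a history, and consider a family of cells that, together with their neighbors, lie in rows after $p$. For each cell $x$ of the family let $1\le M_x\le c\sigma_x$, and let $k_x\le\sigma_x$ be a positive integer. Let $\cT$ be the event that the four diagonal neighbors of each $x$ are $M_x$-balanced. Suppose $G,G'\ge0$ satisfy $G'(\pi',\tau')\ge G(\pi,\tau)$ whenever $X'-X$ and $Y-Y'$ are nonnegative everywhere and at least $k_x$ on each $x$. Then
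\[
\E[G\one_\cT\,|\,p]\le\exp\Big(C\sum_xk_xM_x/\sigma_x\Big)\E[G'\,|\,p].
\]
\end{lemma}

\subsection{Proof of Lemma \ref{lem:tame}}

Let $\cB_y$ be the event in question. If $e^{\eps y}\ge CL^5$, use \eqref{eq:crude}. Otherwise $y=O(\log L)$, and we may assume that $y$ exceeds a large constant. The first $a_0$ rows of $B_{2y}$ then contain no points and have area at most $n$. Let $R$ be the rest of $B_{2y}$.

By FKG and Corollary~\ref{cor:cell} for $S_{n-a_0}$,
\[
\P(E_{S^+}\,|\,p)\ge e^{-Cy^2}\P(E_{S^+\setminus R}\,|\,p).
\]
The event $E_{S^+\setminus R}$ is determined by the points outside $R$. Condition on these points and apply Lemma~\ref{lem:fill} to $B_y\cap R$, with $M=e^{2\eps y}$, $\vartheta\le2e^{-y}$ and $M'=e^{\eps y}/2$. This gives
\[
\mu^p(\cB_y\setminus\cB_{2y})\le e^{Cy^2}\exp(-ce^{\eps y}).
\]
Sum this over $y,2y,4y,\dots$ until \eqref{eq:crude} applies. \qed

\subsection{Proof of Lemma \ref{lem:isolated}}

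We may assume that $\ell$ is large. Put $b=e^{-\ell}n/a$. For $\tau$, FKG gives the bound $\P(Y([a]\times[b])\ge1\,|\,p)\le2e^{-\ell}$. Let $\cB$ be the increasing event that $\pi$ has a point in $[a]\times[b]$.

Set $k=\lfloor\ell^{1/10}\rfloor$. For $1\le m\le k+1$ put $z_m=(m-1)\ell/k$ and $C_m=[ae^{z_m}]\times[be^{\ell-z_m}]$. Let $\cT$ be the event that $X(C_m)\le\ell^{1/4}$ for all $m$ and $X([ae^\ell]\times[be^\ell])\le e^{2K}$. By \eqref{eq:crude} and Lemma~\ref{lem:tame} with $e^{\eps y}=\ell^{1/4}/4$, we have $\mu^p(\cT^c)\le C\exp(-c\ell^{1/8})$.

Choose integers $x_1,\dots,x_k$ with $[x_m,x_m+1]\subset[z_m,z_{m+1}]$. There are at least $(\ell/2k)^k$ choices. Let $\mathcal V$ be the increasing event that $\tau$ has no point in any of the boxes $[ae^{x_m+1}]\times[be^{\ell-x_m}]$. Each box has area $O(n)$, so FKG gives $\mu^p(\cB\cap\mathcal V)\ge c^k\mu^p(\cB)$.

Take a configuration in $E_{S^+}\cap\cB\cap\mathcal V\cap\cT$ extending $p$, and a point $(i_0,j_{k+1})$ of $\pi$ in $[a]\times[b]$. By admissibility $i_0>a_0$. For $1\le m\le k$ choose
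\[
i_m\in(ae^{x_m},ae^{x_m+1}],\quad j_m\in(be^{\ell-x_m-1},be^{\ell-x_m}],\qquad\pi(i_m)>be^\ell,\quad\pi^{-1}(j_m)>ae^\ell.
\]
On $\cT$ the last two conditions exclude at most $e^{2K}$ rows and columns, so there are at least $(cn)^k$ choices. Delete the points $(i_0,j_{k+1})$, $(i_m,\pi(i_m))$ and $(\pi^{-1}(j_m),j_m)$. Insert the points
\[
(i_{m-1},j_m)\quad(1\le m\le k+1),\qquad(\pi^{-1}(j_m),\pi(i_m))\quad(1\le m\le k).
\]
The result is a permutation $\pi'$ with the same first $a_0$ rows.

To see how $X$ changes, do this in two stages. First replace $(i_m,\pi(i_m))$ and $(\pi^{-1}(j_m),j_m)$ by $(i_m,j_m)$ and $(\pi^{-1}(j_m),\pi(i_m))$. This only raises $X$. Then replace $(i_0,j_{k+1})$ and the points $(i_m,j_m)$ by the staircase $(i_{m-1},j_m)$. This lowers $X$ only inside $\bigcup_{m=1}^k[i_m]\times[j_m]$, where $Y=0$. Hence $E_{S^+}$ still holds.

Each inserted point $(i_{m-1},j_m)$ lies in $C_m$, and $\pi'$ has at most $\ell^{1/4}+k+1$ points in $C_m$. The $2k+1$ inserted points determine $\pi$ and all of our choices. So each pair $(\pi',\tau)$ arises at most $(\ell^{1/4}+k+1)^{k+1}n^k$ times. Double counting gives
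\[
(\ell/2k)^k(cn)^k\big(c^k\mu^p(\cB)-\mu^p(\cT^c)\big)\le(\ell^{1/4}+k+1)^{k+1}n^k,
\]
and therefore $\mu^p(\cB)\le Ce^{-k}$. \qed

\subsection{Proof of Lemma \ref{lem:lift}}

Let $N_{--},N_{-+},N_{+-},N_{++}$ count the points of $\pi$ in the four diagonal neighbors of $x$. A \emph{move} at $x$ picks a uniform point in each of the neighbors $-+$ and $+-$ and exchanges their columns. This raises $X$ by one on a rectangle containing $x$, and changes the number of points in no cell other than these four.

Starting from $\cT$, perform $k_x$ moves at each $x$. Throughout, the four counts at $x$ stay within $CM_x\sigma_x$ of their unconditional means, which are of order $\sigma_x^2$. These means have cross-ratio exactly $1$. A given move has probability $1/(N_{-+}N_{+-})$, and its outcome has at most $N_{--}N_{++}$ preimages. So each move at $x$ multiplies the maximum of the density, relative to $\P(\cdot\,|\,p)$, by at most $1+CM_x/\sigma_x$. Perform the reverse moves on $\tau$. The value of $G'$ at the end is at least the value of $G$ at the start, and the lemma follows. \qed

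\section{Decoupling}\label{sec:decouple}

We now prove the main estimate. Rows are specified by their first coordinate $u$.

\begin{proposition}\label{pr:decouple}
Let $I\subset(-\infty,0]$ be an interval of length at least $L^{1/10}$, and let $J\subset\R$ be any interval. Let $S$ and $S'$ be sets of sites that both equal $I\times J$ in the rows of $I$ and that agree in all later rows. Let $\cA$ be an event of the form $\{Z\ge f\}$ on a set of sites in rows after $I$. Then, uniformly,
\[
|\mu_S(\cA)-\mu_{S'}(\cA)|\le Ce^{-L^c}.
\]
\end{proposition}

We cross $I$ in steps. A \emph{step} consists of rows $a_0$, $a_1=\lceil e^Ka_0\rceil$ and $a_2=\lceil e^Ka_1\rceil$, all in $I$ and in $[e^{100K},ne^{-100K}]$. For a large constant $\ell$, put $b_1=\lfloor e^{-\ell}n/a_1\rfloor$ and $b_2=n-b_1$. The step is \emph{regular} if the endpoints of $J$ are at distance at least $K$ from $\lambda(b_1/n)$ and $\lambda(b_2/n)$. For a history $p$ ending in $I$, the measure $\mu^p$ is the same for $S$ and $S'$. Write $\varphi(p)=\mu^p(\cA)$.

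\begin{lemma}\label{lem:step}
Consider a regular step and admissible histories $p_0,p_0'$ of length $a_0$. Their extensions $p_2,p_2'$ of length $a_2$ under $\mu^{p_0}$ and $\mu^{p_0'}$ can be coupled so that $|\varphi(p_2)-\varphi(p_2')|\le Ce^{-K/8}$ with probability at least $c$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pr:decouple}]
If there are no sites before $I$ then $S=S'$. Otherwise $I\subset[-L,0]$, so $I$ contains at least $cL^{1/10}/K$ consecutive steps. All but $O(1)$ of them are regular. By tameness, Lemma~\ref{lem:isolated} for the empty history with $\ell=K/2$, and the bound $\mu_S(h(p)<e^{-L^3})\le e^{-L^3}/\P(E_S)$, the histories at the starts of all these steps are admissible except with $\mu_S$-probability $Ce^{-L^c}$. The same holds for $\mu_{S'}$.

Reveal samples of $\mu_S$ and $\mu_{S'}$ step by step. Use the coupling of Lemma~\ref{lem:step} whenever it applies, and the independent coupling otherwise. Stop when the two values of $\varphi$ are within $Ce^{-K/8}$, or when the steps run out. These values are bounded martingales with means $\mu_S(\cA)$ and $\mu_{S'}(\cA)$. Optional stopping gives
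\[
|\mu_S(\cA)-\mu_{S'}(\cA)|\le Ce^{-K/8}+Ce^{-L^c}+(1-c)^{cL^{1/10}/K}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}

Let $R=(a_1,a_2]\times(b_1,b_2]$ and $\bar R=[a_1,a_2]\times[b_1,b_2]$. Call the columns outside $(b_1,b_2]$ \emph{outer}. For a site $(a,b)\in\bar R$ put
\[
i=\log(a/a_1),\qquad j=\log(\bar b/b_1),\qquad y=\min\{i+j,K\}.
\]
We call $y$ the \emph{level} of the site. Since $\sigma^2\asymp e^{i+j-\ell}$, the field is far from Gaussian only near the two corners of level $0$.

We fix $\eps$ first, then $\ell$, and then a large constant $y_0$. The constants in exponents of the form $C\eps y$ will be absolute. A configuration is \emph{good} if:
\begin{enumerate}
\item[(a)] the first $a_1$ rows have no points in outer columns;
\item[(b)] $[n]^2$ is $e^{\eps K}$-tame, and for each integer $y\in[y_0,K]$ the box $[a_1e^y]\times[b_1e^y]$ and its mirror image are $e^{\eps y}$-tame;
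\item[(c)] $Z\ge0$ on the sites of $S$ in rows $a_1$ to $a_2$, and $Z\ge e^{-3\eps y}\sigma$ at each site of $S$ on the boundary of $\bar R$ with level $y\ge y_0$.
\end{enumerate}

By Lemmas~\ref{lem:tame} and~\ref{lem:isolated}, (a) and (b) hold with $\mu^{p_0}$-probability close to $1$. For (c), apply Lemma~\ref{lem:lift} to the cells containing the boundary sites in question, with $k_x=\lceil Ce^{-3\eps y}\sigma_x\rceil$ and $M_x=Ce^{\eps y}$. Take $G$ to be the indicator of the constraints after row $a_0$, and $G'$ the indicator that (c) also holds. There are $O(1)$ such cells in each unit range of levels below $K$, and $O(L)$ in all. Thus $\sum k_xM_x/\sigma_x\le C\sum e^{-2\eps y}$ is small when $y_0$ is large. We conclude that
\begin{equation}\label{eq:good}
\mu^{p_0}(\text{good})\ge3/4.
\end{equation}

Let $p$ be the history of length $a_1$. For each permutation, label the columns not used by $p$ by their ranks. Let $\omega$ record, for each permutation, the set of ranks used by the rows in $(a_1,a_2]$, together with the points of these rows in outer columns. For $p$ satisfying (a), the law of $\omega$ given $p$ does not depend on $p$. The pair $(p,\omega)$ determines all points outside $R$ in rows up to $a_2$, and the profile at row $a_2$.

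Call $p$ \emph{good} if it arises from some good configuration, and likewise for $\omega$. By \eqref{eq:code} and (b), replacing one good $p$ by another while keeping $\omega$ changes $X(a_2,b)$ and $Y(a_2,b)$ by at most
\begin{equation}\label{eq:zeta}
\zeta(b):=Ce^{\eps K}\sqrt{a_1\bar b/n}\;\one_{\{b_1<b<b_2\}}\le Ce^{\eps K-K/2}\sigma(a_2,b).
\end{equation}
Let $T(p,\omega)$ be the probability, given $p$, that $\omega$ occurs and that $Z\ge0$ on the sites of $S$ in rows $(a_1,a_2]$. The key point is that $T$ nearly factors.

\begin{lemma}\label{lem:factor}
There are positive functions $T_1,T_2$ so that $T(p,\omega)\asymp T_1(p)T_2(\omega)$ for all good $p$ and good $\omega$.
\end{lemma}

We prove this in the next subsection. Let $w(p)$ be the probability, given $p_0$, that $p$ occurs and satisfies the constraints in rows $(a_0,a_1]$. Write $h(p,\omega)$ for the value of $h$ at row $a_2$, which depends only on the profile. Then
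\[
\mu^{p_0}(p,\omega)=w(p)T(p,\omega)h(p,\omega)/h(p_0).
\]
Define $h_\cA$ like $h$, but with the additional requirement that $\cA$ holds, so that $\varphi=h_\cA/h$. Let $h^\pm(\omega)$ and $h_\cA^\pm(\omega)$ be the maxima and minima of $h$ and $h_\cA$ over good $p$. We claim that
\begin{equation}\label{eq:stable}
\sum_{p,\omega\text{ good}}w(p)T(p,\omega)\big[h^+-h^-+h^+_\cA-h^-_\cA\big](\omega)\le e^{-K/4}h(p_0).
\end{equation}

For a profile at row $a_2$, let $\hat h^\pm$ be the maximum and minimum of $h$ over all profiles within $\zeta$ of it. Let $E$ be the event that the constraints in rows $(a_0,a_2]$ hold. By \eqref{eq:code}, $h$ is nondecreasing in $X(a_2,\cdot)$ and nonincreasing in $Y(a_2,\cdot)$. So Lemma~\ref{lem:lift} applies to $G=\one_E\hat h^+$ and $G'=\one_E\hat h^-$. We use the $O(L)$ cells meeting $\{a_2\}\times(b_1,b_2)$, with $k_x=\lceil2\max_x\zeta\rceil$ and $M_x=e^{\eps K}$. Together with \eqref{eq:crude} and \eqref{eq:zeta}, this gives
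\[
\E[\one_E(\hat h^+-\hat h^-)\,|\,p_0]\le CLe^{2\eps K-K/2}h(p_0)+e^{-2L^4}.
\]
The same argument applies to $h_\cA\le h$. Since $h(p_0)\ge e^{-L^3}$, this proves \eqref{eq:stable}.

By \eqref{eq:good} and \eqref{eq:stable}, the sum of $wTh^+$ over good $p$ and $\omega$ is comparable to $h(p_0)$. Let $\nu$ be the probability measure on good $\omega$ proportional to $T_2h^+$. Lemma~\ref{lem:factor} gives
\[
\sum_{p\text{ good}}w(p)T(p,\omega)h^+(\omega)\asymp h(p_0)\,\nu(\omega).
\]
So by \eqref{eq:stable}, the set $\Omega$ on which $h^+-h^-+h_\cA^+-h_\cA^-<e^{-K/8}h^+$ has $\nu(\Omega)\ge1/2$. For $\omega\in\Omega$ we have $\mu^{p_0}(p\text{ is good},\,\omega)\ge c\nu(\omega)$, and $\varphi(p,\omega)$ varies by $O(e^{-K/8})$ over good $p$.

Neither $\nu$ nor $\Omega$ depends on $p_0$. We may therefore couple the two extensions so that, with probability at least $c$, both have a good history at row $a_1$ and they share the same $\omega\in\Omega$. \qed

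\subsection{Proof of Lemma \ref{lem:factor}}

Fix a good $p$ and a good $\omega$, which may come from different good configurations, and condition on both. The constraints outside $R$ hold, so it suffices to factor $\P(E_{S\cap R}\,|\,p,\omega)$.

\emph{Step 1: the boundary data.} Rectangles in the first $a_1$ rows, and rectangles in the outer columns up to row $a_2$, obey the bounds in (b) up to a constant factor. Rectangles $(a_1,a_2]\times J'$ are $Ce^{\eps K}$-balanced. Indeed, suppose $\omega$ comes from a good configuration with history $p'$. The ranks that $J'$ occupies for $p$ are those of an interval $J''$ for $p'$, and tameness of $p$ and $p'$ gives $\big||J'|-|J''|\big|\le Ce^{\eps K}(1+\sqrt{a_1|J'|/n})$.

The values of $Z$ on row $a_1$ depend only on $p$, and those on columns $b_1,b_2$ depend only on $\omega$. By \eqref{eq:zeta}, the bounds in (c) therefore hold on the whole boundary of $\bar R$, with $e^{-3\eps y}$ replaced by $\frac12e^{-3\eps y}$.

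Apply Lemma~\ref{lem:fill} to $R$ with $M=Ce^{\eps K}$. For the boxes of level $y$ in (b) we have $\vartheta\le Ce^{y-K}$, so $M\sqrt\vartheta\le Ce^{\eps y}$. Thus, in rows up to $a_2$, the conditional means of all rectangle counts obey the bounds in (b) up to a constant factor independent of $y_0$. With conditional probability at least $1/2$, so do the counts themselves.

\emph{Step 2: removing the rim.} The \emph{rim} consists of the sites of $S\cap R$ that have level at most $y_0+1$ or satisfy
\begin{equation}\label{eq:rim}
\min\Big\{\frac{a-a_1}{a_1},\ \frac{a_2-a}{a_2},\ \frac{\bar b-b_1}{b_1}\Big\}\le e^{-10\eps y}.
\end{equation}
Consider a site of level above $y_0+1$ satisfying \eqref{eq:rim}. Its projection to the nearby side of $\bar R$ lies in $S$, because the step is regular. On the event of Step~1, the values of $Z$ at the two sites differ by at most $Ce^{\eps y}(1+e^{-5\eps y}\sigma)$. This is smaller than the lower bound on $Z$ at the projection. So all these constraints hold with probability at least $1/2$.

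At a site of $S$ with level at most $y_0+1$ and $b\le n/2$, we have
\[
Z(a,b)=Z(a_1,b)+Z(a,b_1)+Z\big((a_1,a]\times(b_1,b]\big).
\]
The first two terms are nonnegative. So these constraints hold if $\tau$ has no points in $R\cap([a_1e^{y_0+1}]\times[b_1e^{y_0+1}])$. This count is hypergeometric with bounded mean and small sampling fractions, so it vanishes with probability at least $c$. The other corner is symmetric. By FKG, deleting any set of rim constraints changes $\P(E_{S\cap R}\,|\,p,\omega)$ by a bounded factor.

\emph{Step 3: passing to the Gaussian field.} Give $R$ its own coordinates
\[
s=\frac{a-a_1}{a_2-a_1},\qquad t=\frac{b-b_1}{b_2-b_1},\qquad q=(\lambda(s),\lambda(t)),\qquad m=|R|/n.
\]
For the rest of the proof, cells refer to the coordinates $q$. The functions $i,j,y$ are $1$-Lipschitz in $q$. Keep only the constraints in cells that contain a site of $S\cap R$ outside the rim, and assign to each such cell the level of one such site. There are $O(y^2)$ cells with level in $[y,y+1]$ when $y+1<K$, and $O(L^2)$ cells in all. On these cells,
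\[
\sigma_q\ge ce^{-10\eps y}\sigma\ge e^{y/3}.
\]

In cells of level below $K/2$, group the sites of $S$ into $O(e^{6y})$ rectangular blocks of diameter at most $e^{-3y}$. In the other cells, use single sites as blocks. Let $\cQ$ contain one site from each block. The remaining constraints imply that $Z\ge0$ on $\cQ$. Conversely, they hold if $X(q^-)\ge Y(q^+)$ for the lowest and highest corners of every block, where for $b>n/2$ we use the mirror image of this condition. By Step~1, passing from a site of $\cQ$ to the corners of its block changes the conditional mean of the constraint by $O(e^{\eps y})$.

The random part of $X(a,b)$ is the counting function of a uniform permutation of size $k=X(R)$, evaluated at
\[
a^*=X\big((a_1,a]\times(b_1,b_2]\big),\qquad b^*=X\big((a_1,a_2]\times(b_1,b]\big).
\]
At most $e^{2K}$ points lie in outer columns up to row $a_2$, while $a_1\ge e^{100K}$. Also $m\min\{t,1-t\}\ge ce^{K-10\eps y}$. By Step~1, the four ratios in Proposition~\ref{pr:compare} are therefore $1+O(e^{-K/3}+e^{-3y})$, and the same holds for $Y$.

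We next compute the conditional mean. We have $a^*/k=s+O(e^{2K}/a_2)$ and
\[
\E[X(a,b)\,|\,p,\omega]=X(a_1,b)+X(a,b_1)+a^*b^*/k.
\]
Put $B_r(a)=Z(a,b_r)-sZ(a_2,b_r)$ for $r=1,2$. For $b\le n/2$, and then for all $b$ by symmetry, it follows that
\[
\E[Z(a,b)\,|\,p,\omega]=(1-s)Z(a_1,b)+sZ(a_2,b)+(1-t)B_1(a)+tB_2(a)+O(e^{2K}\bar b/n).
\]
The error is $O(e^{-K}\sigma)$. Fix a good history $p_*$, and let $Z_*(a_2,b)$ be computed from $(p_*,\omega)$. Define
\[
f_p=-\frac{(1-s)Z(a_1,b)}{\sigma_q},\qquad f_\omega=-\frac{sZ_*(a_2,b)+(1-t)B_1(a)+tB_2(a)}{\sigma_q}.
\]
These depend only on $p$ and only on $\omega$, respectively. By \eqref{eq:zeta}, both events in the block sandwich have the form $\{\xi\ge f_p+f_\omega+O(e^{-y/4})\}$.

Since $\sigma\asymp e^{(i+j)/2}$ and $s\le Ce^{i-K}$, the balance bounds give
\[
|Z(a_1,b)|\le Ce^{\eps y-i/2}\sigma,\qquad|B_r(a)|\le Ce^{\eps y-j/2}\sigma,\qquad s|Z_*(a_2,b)|\le Ce^{\eps K+(i-K)/2}\sigma.
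\]
Consequently,
\begin{equation}\label{eq:obstacles}
|f_p|\le e^{C\eps y-i/3},\qquad|f_\omega|\le e^{C\eps y}\big(e^{-j/3}+e^{(i-K)/3}\big).
\end{equation}
For small $\eps$ and large $y_0$, Proposition~\ref{pr:compare} applies to both events with $\Lambda_x=e^{y/10}$. Lemma~\ref{lem:shift} absorbs the errors $O(e^{-y/4})$, and we obtain
\[
\log\P(E_{S\cap R}\,|\,p,\omega)=\Phi(f_p+f_\omega)+O(1).
\]

\emph{Step 4: separating $p$ from $\omega$.} The balance bounds for thin rectangles show that, between points $q,q'\in\cQ$ at distance at most $1$, each of $f_p$ and $f_\omega$ changes by at most $e^{C\eps y}(|q-q'|^{1/2}+e^{-y/3})$. Take a smooth partition of unity whose bumps have scale $e^{-C_1\eps y}$. Multiply each bump by the value of $f_p$ at a point of $\cQ$ in its support, or by $0$ if there is none, and call the sum $g_p$. Define $g_\omega$ in the same way.

If $C_1$ is a large absolute constant and $\eps$ is small, Lemma~\ref{lem:shift} gives $\Phi(f_p+f_\omega)=\Phi(g_p+g_\omega)+O(1)$. The $C^4$ norms of $g_p$ and $g_\omega$ on each cell satisfy \eqref{eq:obstacles} with a larger absolute constant $C$.

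Now apply Lemma~\ref{lem:interact}. Let the cells $x$ and $x'$ have parameters $(i,j,y)$ and $(i',j',y')$. By the Lipschitz property, both $i+j'+|x-x'|$ and $i+(K-i')+|x-x'|$ are at least $\max\{y,y'\}-C$. Hence
\[
|\Phi(g_p+g_\omega)-\Phi(g_p)-\Phi(g_\omega)+\Phi(0)|\le C\sum_{x,x'}e^{(C\eps-1/16)(y+y')}\le C
\]
for small $\eps$. The lemma follows with $T_1(p)=e^{\Phi(g_p)}$ and $T_2(\omega)=\P(\omega\,|\,p_*)e^{\Phi(g_\omega)-\Phi(0)}$. \qed

\section{The asymptotic formula}\label{sec:formula}

For $B\subset\R^2$ write $F(B)=\log\P(E_B)$, so that $F(\R^2)=\log\P(\pi\le\tau)$. For $\rho_1,\rho_2>0$, let $B_{u,v}$ be the $\rho_1\times\rho_2$ box centered at $(u,v)$, and put
\[
\Psi_n(\rho_1,\rho_2)=\iint F(B_{u,v})\,du\,dv,\qquad G(\rho_1,\rho_2)=\log\P(U\ge0\text{ on }B_{0,0}).
\]
Fix a large number $L_0$, set $\rho=L_0^{1/9}$, and consider all $n$ with $L\in[L_0,4L_0]$. The first lemma localizes the probability, and the second evaluates the local terms.

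\begin{lemma}\label{lem:local}
We have $F(\R^2)=\rho^{-2}\big[\Psi_n(2\rho,2\rho)-2\Psi_n(\rho,2\rho)+\Psi_n(\rho,\rho)\big]+O(e^{-L^c})$.
\end{lemma}

\begin{lemma}\label{lem:poly}
For $\rho_1,\rho_2\in\{\rho,2\rho\}$ there are numbers $c_0,c_1$, depending only on $L_0,\rho_1,\rho_2$, so that
\[
\Psi_n(\rho_1,\rho_2)=2G(\rho_1,\rho_2)L^2+c_1L+c_0+O(e^{-L^c}).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $L_0=2^k$. The two lemmas give a quadratic polynomial $P_k$ so that
\[
\log\P(\pi\le\tau)=P_k(L)+O(e^{-L^c})\qquad\text{for }L\in[2^k,2^{k+2}].
\]
Compare $P_k$ and $P_{k+1}$ at three values of $\log n$ near $2L_0$, $3L_0$ and $4L_0$. This shows that their coefficients differ by $O(e^{-L_0^c})$. So $P_k$ converges to a polynomial $P$, and after decreasing $c$ we have $\log\P(\pi\le\tau)=P(L)+O(e^{-L^c})$ for all large $n$.

Molchan \cite[Thm.~1, Cor.~3, Thm.~5]{Mol} proved that $G(r_1T,r_2T)\sim-\frac\psi2r_1r_2T^2$ as $T\to\infty$, for fixed $r_1,r_2>0$. The leading coefficient of $P$ is therefore
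\[
\lim_{\rho\to\infty}2\rho^{-2}\big[G(2\rho,2\rho)-2G(\rho,2\rho)+G(\rho,\rho)\big]=-\psi.
\]
Writing $P(L)=-\psi L^2-\alpha L+\log A$ completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:local}}

Let $I_1,I_2,I_3$ be consecutive intervals with $|I_2|=\rho\ge2L^{1/10}$. Fix an interval $J$ and abbreviate $F(I\times J)$ to $F(I)$. We claim that
\begin{equation}\label{eq:markov}
F(I_1\cup I_2\cup I_3)-F(I_1\cup I_2)=F(I_2\cup I_3)-F(I_2)+O(e^{-L^c}).
\end{equation}
By symmetry we may assume that half of $I_2$ lies in $(-\infty,0]$. On both sides, add the constraints of $I_3\times J$ one cell at a time. There are $O(L^2)$ cells. Each resulting conditional probability is at least $c$, by FKG and Corollary~\ref{cor:cell}. Corresponding conditional probabilities differ by $O(e^{-L^c})$, by Proposition~\ref{pr:decouple}. This proves \eqref{eq:markov}.

Apply \eqref{eq:markov} with $I_1=(-\infty,u]$, $I_2=(u,u+\rho]$ and $I_3=(u+\rho,u+2\rho]$. Sum over $u\in\theta+\rho\Z$, and average over $\theta\in[0,\rho)$. The left side telescopes, and only $O(L)$ terms are nonzero, so
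\[
F(\R\times J)=\frac1\rho\int\big[F((u,u+2\rho]\times J)-F((u,u+\rho]\times J)\big]\,du+O(e^{-L^c}).
\]
Use this with $J=\R$, and then apply the transposed identity to each term of the integrand. \qed

\subsection{Proof of Lemma \ref{lem:poly}}

Put $d=L-|u|-|v|$, $D=L_0^{1/3}$ and $D'=L_0^{1/2}$. Only $|u|,|v|\le L+\rho$ contribute to $\Psi_n$. Each box has $\P(E_{B_{u,v}})\ge e^{-C\rho^2}$, and $\rho^2=o(L^{1/4})$. So an additive error $O(e^{-cL^{1/4}})$ in this probability gives an error of the same form in $F(B_{u,v})$. We treat four regions.

\emph{The interior: $d\ge D$.} Corollary~\ref{cor:bulk} gives $F(B_{u,v})=G(\rho_1,\rho_2)+O(e^{-cL^{1/4}})$. This region has area $2(L-D)^2$.

\emph{The exterior: $d\le-D$.} If the box contains a site, then it lies in one quadrant. Up to symmetry it is contained in a box $[a]\times[b]$ with $ab/n\le e^{-D/2}$. Such a box is empty of points of $\tau$ except with probability $e^{-D/2}$, so $F(B_{u,v})=O(e^{-D/2})$.

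\emph{The sides: $|d|<D$ and $|u|,|v|\ge D'$.} By symmetry let $u,v<0$. The box lies in $[a]\times[b]$ with $a=\lceil ne^{u+\rho}\rceil$ and $b=\lceil ne^{v+\rho}\rceil$. Here $ab/n\le e^{2D}$ and $e^{D'/2}\le a,b\le ne^{-D'/2}$. Fix $N\le e^{3D}$ points of $[a]\times[b]$ in distinct rows and columns. The probability that these are exactly the points of $\pi$ in $[a]\times[b]$ is
\[
\frac{(n-b)_{a-N}}{(n)_a}=n^{-N}e^{-ab/n}\big(1+O(e^{-cD'})\big),
\]
where $(x)_k$ is the falling factorial. So, up to total variation $O(e^{-cD'})$, the points of $\pi$ and $\tau$ there are the roundings of two independent Poisson processes of intensity $1/n$.

Except with probability $O(e^{-cD'})$, two further changes preserve the relative order of the coordinates of all points and all sides of the box. The first is undoing the rounding, and the second is replacing $\lambda(s)$ by $\log s$ in the definition of the box. The Poisson processes are invariant under rescaling of the axes, with the corresponding change of intensity. So the resulting probability depends only on $L+u+v=d$. Thus $F(B_{u,v})=F_1(d)+O(e^{-cL^{1/4}})$ for a function $F_1$ independent of $n$. The sides contribute
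\[
4\int_{-D}^D(L-r-2D')F_1(r)\,dr,
\]
which is affine in $L$.

\emph{The corners: $|d|<D$ and $\min\{|u|,|v|\}<D'$.} Consider the corner with $u<0$ and $|v|<D'$; the other three are symmetric. Put $r=u+L=d+|v|$. Only rows $a\le e^{2D'}=n^{o(1)}$ are involved. Outside a set of $r$ of measure $n^{-1/2}$, the rows of the box are exactly those with $|\log a-r|\le\rho_1/2$. Up to total variation $n^{-1/2}$, the values of $\pi/n$ and $\tau/n$ in the first $e^{2D'}$ rows are the roundings of independent uniform variables on $[0,1]$. Rounding changes the event with probability at most $n^{-1/2}$.

So, off the exceptional set, $F(B_{u,v})=F_2(r,v)+O(n^{-1/3})$ for a function $F_2$ independent of $n$. Both $F$ and $F_2$ are $O(\rho^2)$ almost everywhere, so the exceptional set is negligible. The range of $(r,v)$ does not depend on $n$. The corners therefore contribute a constant.

Adding the four contributions proves the lemma, since the errors are integrated over an area $O(L^2)$. \qed

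\section{The scaling limit}\label{sec:limit}

Let $\mu=\P(\cdot\,|\,\pi\le\tau)$, and let $\P_\rho$ be the law of $\bb$ given that $U\ge0$ on $[-\rho,\rho]^2$. The laws $\P_\rho$ are exactly the conditioned laws in Theorem~\ref{th:limit}.

\begin{lemma}\label{lem:orthant}
Let $2L^{1/10}\le\rho\le L^{1/9}$ and fix $k$. For $z_1,\dots,z_k\in[L^{-13},1-L^{-13}]^2$ and $|r_i|\le L^7$,
\[
\mu(V_n(z_i)\ge r_i\ \forall i)=\P_\rho(\bb(z_i)\ge r_i\ \forall i)+O(e^{-L^c}).
\]
\end{lemma}

\begin{proof}
Replacing each $z_i$ by a nearest site changes $V_n(z_i)$ by $O(n^{-1/2})$. These sites have positions of size $O(\log L)$. Proposition~\ref{pr:decouple} with $I=[-\rho,-\rho/2)$ lets us delete the constraints with $u<-\rho$. Three more applications, using the symmetries, leave only the constraints in $[-\rho,\rho]^2$. Now apply Corollary~\ref{cor:bulk}. Its error, and the effect of changing the thresholds by $O(n^{-1/2})$, are negligible compared with $\P(E_{[-\rho,\rho]^2})\ge e^{-C\rho^2}$.
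\end{proof}

\begin{lemma}\label{lem:moments}
Uniformly in $\rho$, we have $\E_\rho|\bb(z)-\bb(z')|^{16}\le C|z-z'|^8$ for all $z,z'\in[0,1]^2$. Also $\P_\rho(U\ge\eta\text{ on }x)\ge1-C\eta$ for every cell $x\subset[-\rho,\rho]^2$ and $0<\eta\le1$.
\end{lemma}

\begin{proof}
By a limiting argument it suffices to condition on $U\ge0$ on a finite set $\cQ$. The second claim is then Lemma~\ref{lem:shift}.

Under a Gaussian measure conditioned on a convex set, the centered absolute moments of order at least one of a linear functional are at most the unconditioned ones \cite[Thm.~5.1]{BL}. So it remains to bound the conditional mean. By the Cameron--Martin formula, the conditional mean of $U(z)$ is $\sum_q\gamma_q\Gamma(z-q)$, where $\gamma_q=-\partial_q\Phi(0)\ge0$. By Lemma~\ref{lem:shift}, the $\gamma_q$ in any one cell sum to $O(1)$. The mean of $U$ is thus bounded and Lipschitz, and so the mean of $\bb$ is H\"older continuous with exponent $1/2$, uniformly in $\cQ$.
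\end{proof}

\begin{proof}[Proof of Theorem \ref{th:limit}]
By Lemma~\ref{lem:moments} and Kolmogorov's criterion, the laws $\P_\rho$ are tight. Given $\rho\le\rho'\le2\rho$ with $\rho$ large, choose the least $n$ with $L\ge(2\rho)^9$. Lemma~\ref{lem:orthant} applies to both $\rho$ and $\rho'$. So any fixed event $\{\bb(z_i)\ge r_i\ \forall i\}$ with interior points $z_i$ has probabilities under $\P_\rho$ and $\P_{\rho'}$ that differ by $O(e^{-\rho^c})$. These probabilities therefore converge, and $\P_\rho$ has a weak limit $\ee$. The second part of Lemma~\ref{lem:moments} shows that $\ee>0$ on $(0,1)^2$. Lemma~\ref{lem:orthant} shows that the finite-dimensional distributions of $V_n$ under $\mu$ converge to those of $\ee$.

We next prove that $V_n$ is tight. Except with $\mu$-probability $e^{-L^4}$, the square $[n]^2$ is $L^5$-tame. Then $|V_n|\le L^6$, and $V_n$ oscillates by $O(1/L)$ over distances $O(L^{-12})$. So it suffices to control $V_n$ on the dyadic grids of mesh $2^{-j}\ge L^{-12}$.

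Let $z,z'$ be neighbors in such a grid and let $\gamma=2^{-j/4}$. The disjoint events
\[
\{r\le V_n(z')<r+\gamma/2,\ V_n(z)\ge r+\gamma\},\qquad r\in\tfrac\gamma2\Z,
\]
cover $\{V_n(z)-V_n(z')\ge\gamma\}$, and each forces $V_n(z)-V_n(z')\ge\gamma/2$. Each is a difference of two events covered by Lemma~\ref{lem:orthant}, since both fields vanish on the boundary of the square. On the tame event only $L^{O(1)}$ values of $r$ matter. With Lemma~\ref{lem:moments}, this gives
\[
\mu\big(|V_n(z)-V_n(z')|\ge2^{-j/4}\big)\le C2^{-4j}+O(e^{-L^c}).
\]
A union bound over the $O(4^j)$ neighboring pairs at each level, followed by dyadic chaining, proves tightness. Hence $V_n\to\ee$.

Finally we treat the length. Put $\widetilde X(a,b)=X(a,b)-ab/n$. Then
\[
\inv(\pi)=\sum_i\big(i-X(i,\pi(i))\big)=\binom{n+1}2-\frac1n\sum_ii\pi(i)-\sum_i\widetilde X(i,\pi(i)).
\]
The sums $\sum_ii\pi(i)$ and $\sum_{a,b}\widetilde X(a,b)$ differ by a quantity depending only on $n$. Suppose $[n]^2$ is $L^5$-tame, and cut it into rectangles with sides of order $n^{9/10}$. On each of them $\widetilde X$ oscillates by $O(L^5n^{9/20})$, and the number of points has relative error $O(L^5n^{-2/5})$. Since $|\widetilde X|\le2L^5\sqrt n$, we get $\sum_i\widetilde X(i,\pi(i))=\frac1n\sum_{a,b}\widetilde X(a,b)+o(n^{3/2})$. The same holds for $\tau$, so
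\[
\inv(\tau)-\inv(\pi)=\frac2n\sum_{a,b}Z(a,b)+o(n^{3/2})=n^{3/2}\Big(2\sqrt2\int_0^1\!\!\int_0^1V_n(s,t)\,ds\,dt+o(1)\Big).
\]
The convergence of $V_n$ completes the proof.
\end{proof}

\end{document}
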